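\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{hyp}[equation]{Hypothesis}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\VV}{\mathbb V}\newcommand{\PP}{\mathbb P}\newcommand{\BB}{\mathbb B}
\newcommand{\ad}{\mathbf A}\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}\newcommand{\Cp}{\CC_p}
\newcommand{\CO}{\mathcal O}\newcommand{\CQ}{\mathcal Q}\newcommand{\CW}{\mathcal W}
\newcommand{\CA}{\mathcal A}\newcommand{\CD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}\newcommand{\CH}{\mathcal H}\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}\newcommand{\CS}{\mathcal S}
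\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}\newcommand{\fp}{\mathfrak p}
\newcommand{\brho}{\boldsymbol\rho}\newcommand{\Ola}{\CO^{\mathrm{la}}}
\newcommand{\lc}{\log\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Col}{Col}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\HT}{HT}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\av}{av}\DeclareMathOperator{\tr}{tr}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Relations between the branches]{Square root $p$-adic $L$-functions:\\ relations between the branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about a question raised in the introduction to Harris's article \cite{H}. When a conjugate self-dual automorphic representation moves in a $p$-adic family, its classical specializations fall into chambers, according to the position of their weights. Every chamber of root number $+1$ should carry a $p$-adic analytic function whose square interpolates the central values in that chamber. Harris calls these functions the \emph{branches} of the square root $p$-adic $L$-function. He constructs one of them, and points out how little is known about the way they are related. No classical point belongs to two chambers, so interpolation by itself gives no relation at all.

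In low rank the link is provided by Galois cohomology. Heegner classes, which live in a chamber of root number $-1$, determine the branches in the neighboring chambers \cite{BDP,CH,LZZ,BD}, and diagonal cycles do the same for triple products \cite{DR}. A first step toward such a formula for $U(2,1)\times U(1,1)$ is taken in \cite{HHY}. Loeffler and Zerbes \cite{LZ2} and Lai \cite{Lai} have proposed a general picture, in which \emph{every} chamber of root number $-1$ carries an Iwasawa cohomology class and every wall carries an explicit reciprocity law. In general rank, a candidate for the class has been available only in the chamber where the weights are balanced. For $GL(2)$, other chambers are studied in \cite{CD} and \cite{IP}.

We establish this picture, in all chambers, for the anticyclotomic twists of a regular conjugate self-dual cuspidal representation $\Pi$ of $GL(N)$ over a CM field $E$. Here $N$ is arbitrary, and $\Pi$ is ordinary at $p$ and satisfies the mild further conditions of Hypothesis \ref{hyp}. The result is Theorem \ref{main}, and it has two consequences.

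The first is that \emph{the branches satisfy quadratic equations}. Suppose $[E:\QQ]\ge 8$, fix a chamber of root number $+1$, and choose four of its walls, belonging to four different primes of the totally real subfield. Write $\CL_I$ for the branch reached by crossing the walls in $I\subset\{1,2,3,4\}$. Then
\begin{equation}\label{wick}
\CL_\emptyset\,\CL_{1234}=c_1\,\CL_{12}\,\CL_{34}+c_2\,\CL_{13}\,\CL_{24}+c_3\,\CL_{14}\,\CL_{23},
\end{equation}
where each $c_i$ is a non-zero constant times a group-like element of the Iwasawa algebra. The eight functions have disjoint ranges of interpolation. Up to their coefficients, the equations we obtain are Cartan's equations for the coordinates of a pure spinor.

The second consequence, Theorem \ref{zeta}, computes the ratio of two branches in terms of Galois cohomology. If the Selmer groups in the chambers of root number $+1$ are torsion, as expected, it follows that all the branches come from one zeta element. This is more than the main conjectures predict, since they determine each branch only up to a unit of the Iwasawa algebra.

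The proof begins by adding $N$ Hecke characters to $\Pi$, in such a way that the given chamber becomes the balanced one. The use of endoscopy for such purposes goes back to \cite{BR}, and it is suggested for the present problem in \cite{Lai}, following \cite{CD}. We then take one of Kudla's special cycles on a Shimura variety for $U(2N-1,1)$, as in \cite{LL,Di}, and interpolate its class by the open orbit method of \cite{LRZ}. The central step is the reciprocity law. On a wall, the section that defines the class acquires a simple pole. Using the geometric Sen theory of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}, we show that the dual exponential of the class is the period, in coherent cohomology, attached to the residue of that section. The theta correspondence identifies the square of this period with a central value. The added characters contribute only Katz $p$-adic $L$-functions, which are known not to vanish. The relations then follow from global duality.

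The Rankin--Selberg products of \cite{H} are covered when the tensor product is automorphic and satisfies our hypotheses. Automorphy is known for $U(2)\times U(1)$ and $U(3)\times U(2)$ \cite{KS}. We do not treat imaginary quadratic fields or full Hida families, we do not determine the $c_i$, and we do not prove that the branches are non-zero. Like \cite{H}, the paper relies on the endoscopic classification for unitary groups \cite{Mok,KMSW}.

\section{Signatures and branches}

\subsection{The representation}
Let $E$ be a CM field whose maximal totally real subfield $F$ has degree $g\ge2$, and let $p$ be an odd prime that splits completely in $E$. We fix an isomorphism $\CC\simeq\Cp$. The letter $w$ always denotes a place of $E$ above $p$, or equivalently a complex embedding. The cyclotomic character has Hodge--Tate weight $1$, class field theory is normalized geometrically, and $\psi$ is the standard additive character.

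Let $\Pi$ be a cuspidal automorphic representation of $GL(N,\ad_E)$ with $\Pi^c\simeq\Pi^\vee$. We assume that each archimedean parameter is a sum of $N$ distinct characters $(z/\bar z)^a$ with $a\in\frac12+\ZZ$. There is a $p$-adic representation $\rho$ of $G_E$ with $L(s,\rho)=L(s+\frac12,\Pi)$ and $\rho^c\simeq\rho^\vee(1)$. It is compatible with $\Pi$ at all finite places, and $\Pi$ is tempered \cite{Ca}. The ring of integers $\CO$ of the coefficient field will be enlarged when necessary.

\begin{hyp}\label{hyp}
\begin{itemize}
\item[(a)] Each $\Pi_w$ is a principal series, and $\rho|_{G_{E_w}}$ has a stable flag $\Fil^a_w$, with $\dim\Fil_w^a=a$. The Hodge--Tate weights of the characters $\delta_{w,a}=\Fil^a_w/\Fil^{a-1}_w$ decrease with $a$.
\item[(b)] The representation $\rho$ is absolutely irreducible, and the Zariski closure of its image in $PGL(N)$ is connected.
\item[(c)] At some finite place $v_0$ of $F$ that does not split in $E$, the parameter of $\Pi$ contains an irreducible conjugate symplectic summand with odd multiplicity.
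\end{itemize}
\end{hyp}

This hypothesis is in force throughout. Condition (c) is automatic for odd $N$, and it holds if $\Pi_{v_0}$ is square integrable. For example, take a modular elliptic curve over $F$ with good ordinary reduction above $p$ and multiplicative reduction at a place inert in $E$. Any odd symmetric power that is automorphic satisfies the hypothesis.

\subsection{Anticyclotomic twists}
Let $\Gamma\simeq\Zp^g$ be the Galois group of the anticyclotomic $\Zp^g$-extension of $E$. Put $\Lambda=\CO[[\Gamma]]$, and let $\CQ$ be the fraction field of $\CO_{\Cp}[[\Gamma]]$. A \emph{monomial} is an element of $\Cp^\times\cdot\Gamma$. We write $x\doteq y$ if $x$ is a monomial times $y$.

The \emph{type} of a locally algebraic character $\chi$ of $\Gamma$ is the collection $j=(j_w)$ of its Hodge--Tate weights, so that $j_{\bar w}=-j_w$. We also write $\chi$ for the corresponding automorphic character of $U(1)$ and for its base change. It is trivial at all non-split finite places. ``Almost all $\chi$ of type $j$'' means all those outside the zero set of some non-zero element of $\CO_{\Cp}[[\Gamma]]$. Such characters are Zariski dense, and almost all of them are highly ramified at every $w$. For two functions of $\chi$, we write $x(\chi)\doteq y(\chi)$ \emph{on $j$} if there is a monomial $m$ with $x(\chi)=m(\chi)y(\chi)$ for almost all $\chi$ of type $j$.

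A \emph{signature} is a collection $r=(r_w)$ of non-negative integers with $r_w+r_{\bar w}=N$. The signature of $\chi$ is obtained by counting the positive weights of $\rho\otimes\chi$ at each $w$. If $r_w>0$, let $r-w$ be the signature obtained by lowering $r_w$ and raising $r_{\bar w}$ by one. The root number of $\Pi\otimes\chi$ depends only on the signature, and it changes sign from $r$ to $r-w$. We call $r$ \emph{even} or \emph{odd} according as the root number is $+1$ or $-1$.

A type of signature $r$ is a \emph{corner} of $r$ if, for every $w$, the representation $\rho\otimes\chi$ has the weight $0$ at $w$ or at $\bar w$. The types of signature $r$ form a product of $g$ intervals or half-lines, and the corners are its vertices.

Write $\gamma(\cdot)$ for the $\gamma$-factor at $s=0$ of the Weil--Deligne representation attached to a de Rham representation. Thus $\gamma(\delta)\gamma(\delta^\vee(1))=\pm1$. For $\chi$ of signature $r$ put
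\[
L^*(\Pi,\chi)=\prod_w\gamma(\Fil_w^{r_w}\otimes\chi)^{-1}\cdot L^{(p)}(\tfrac12,\Pi\otimes\chi),
\]
where the factors at $p$ and $\infty$ are omitted from $L^{(p)}$. This is the modification prescribed by Coates and Perrin-Riou.

\begin{defn}\label{branch}
Let $r$ be even. A $p$-adic $L$-function of signature $r$ is an element $L_r\in\CQ$ such that $L_r(\chi)\doteq L^*(\Pi,\chi)$ on every corner of $r$. The branch of signature $r$ is a square root $\CL_r$ of $L_r$ in an algebraic closure $\bar\CQ$.
\end{defn}

One corner already determines $L_r$ up to a monomial. Periods and archimedean factors depend only on the type, and are absorbed in $\doteq$. By density, $L_r$ agrees up to a monomial with any other function that interpolates $L^*(\Pi,\chi)$ in this chamber. Such functions are the subject of \cite{EHLS}, but we will prove existence directly.

\subsection{Coleman maps}
Let $\brho=\rho\otimes\Lambda$, with the tautological action of $G_E$ on $\Lambda$. Galois cohomology of $\brho$ and its subquotients is always tensored with $\CQ$. The local cohomology away from $p$ then vanishes, because by purity it vanishes at $\chi=1$. At $w$, it is concentrated in degree $1$ and has dimension $N$. It inherits a flag, again denoted $\Fil^a_w$.

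If $X$ is a de Rham representation and $z\in H^1(E_w,X)$, we use Kato's description of the dual exponential \cite{Ka}. The element $\exp^*z\in X\otimes_{\CO}\Cp$ is the Galois invariant for which $z=\exp^*z\cdot\lc$, over a sufficiently large finite extension of $E_w$. Choose a basis of each $\delta_{w,a}$. There are isomorphisms
\[
\Col_{w,a}:H^1(E_w,\delta_{w,a}\otimes\Lambda)\to\CQ
\]
such that, on any type for which $\delta_{w,a}\chi$ has weight $0$,
\begin{equation}\label{col}
\Col_{w,a}(z)(\chi)\doteq\gamma(\delta_{w,a}\chi)\exp^*(z_\chi).
\end{equation}
Conjugate self-duality and Tate duality give a perfect pairing $\langle\ ,\ \rangle_w$ of $H^1(E_w,\brho)$ with $H^1(E_{\bar w},\brho)$. Under it $\Fil^a_w$ annihilates $\Fil_{\bar w}^{N-a}$, and
\begin{equation}\label{dual}
\langle x,y\rangle_w\doteq\Col_{w,a}(x)\Col_{\bar w,N+1-a}(y)\qquad(x\in\Fil^a_w,\ y\in\Fil_{\bar w}^{N+1-a}).
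\end{equation}
These are the interpolation and duality formulas for Perrin-Riou's regulator in rank one; see \cite[\S4]{LZ1} or \cite{Na}. Finally, global duality gives
\begin{equation}\label{recip}
\sum_w\langle x_w,y_{\bar w}\rangle_w=0\qquad(x,y\in H^1(E,\brho)).
\end{equation}
By the Poitou--Tate sequence, the image $\CH$ of $H^1(E,\brho)$ in $\bigoplus_wH^1(E_w,\brho)$ is its own annihilator. It therefore has dimension $gN$.

\section{Unitary group Shimura varieties}\label{shim}

Until \S\ref{mainsec} we fix an odd signature $s$. After twisting $\Pi$, we may assume that the trivial character has signature $s$. A \emph{wall} will mean a pair $(w,j)$, where $s_w>0$ and $j$ is a corner of $s-w$ on which $\delta_{w,s_w}\chi$ has weight $0$. There are finitely many walls. Put $n=2N$ and $d=N-1$.

\subsection{Enlarging $\Pi$}
Choose conjugate symplectic algebraic Hecke characters $\eta_1,\dots,\eta_N$ with the following properties.
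\begin{itemize}
\item[(i)] At each $w$ their weights are distinct and differ from those of $\rho$, and exactly $N-s_w$ of them are positive. They are so large in absolute value that twisting by the type of a wall does not change their signs.
\item[(ii)] Each $\eta_i$ has root number $+1$.
\item[(iii)] The $\eta_{i,v_0}$ are distinct and do not occur in the parameter of $\Pi_{v_0}$.
\end{itemize}
This is possible. First choose the infinity types. The product of the compact groups $U(1)(F_v)$, over all non-split $v$, embeds in $U(1)(F)\backslash U(1)(\ad)$. So we can alter finitely many non-split components at will, leaving the others fixed. We do so at $v_0$ to get (iii), and at another inert place to correct the root number.

Put $\Pi^\sharp=\Pi\boxplus\eta_1\boxplus\dots\boxplus\eta_N$, with Galois representation $\rho^\sharp$. Its weights at $w$ are $h_0<\dots<h_{n-1}$, with $h_{N-1}\le0<h_N$. Define
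\[
\lambda_{a+1}=a-d-h_a,\qquad\lambda^+=(\lambda_1,\dots,\lambda_N),\qquad\lambda^-=(\lambda_{N+1},\dots,\lambda_n).
\]
Then $\lambda$ is dominant and \emph{balanced}, meaning that $\lambda_N\ge0\ge\lambda_{N+1}$. Twisting by a character of type $j$ replaces $\lambda$ by $\lambda-j_w$. On a wall $(w,j)$ the twisted weight has $\lambda_{N+1}=1$ at $w$, and it is balanced away from $w$ and $\bar w$.

\subsection{The Shimura variety}
For each finite place $v$, let $\VV_v$ be the hermitian space of dimension $n$ on which the representations with parameter $\Pi^\sharp_v$ have non-zero theta lift to $U(N,N)$. At infinite places let $\VV_v$ be positive definite; it has the same property because $\lambda$ is balanced. The invariant of $\VV_v$ is given by the local root number \cite{HKS,GI,Pa}. Since $\Pi^\sharp$ has root number $-1$, the adelic space $\VV$ is incoherent.

Let $G=U(\VV)$. For neat $K\subset G(\ad_f)$, let $Z=Z_K$ be the associated projective Shimura variety over $E$, of dimension $n-1$ \cite[Appendix C]{Liu}. Through the embedding $w$, it is the canonical model attached to the nearby hermitian space $V(w)$. This space has signature $(n-1,1)$ at $w$ and agrees with $\VV$ elsewhere. We choose the sign of the Shimura datum so that the local system attached to the standard representation $\VV_w=\VV\otimes_EE_w$ has weights $(1,0,\dots,0)$ at $w$.

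Choose one place in each pair $\{w,\bar w\}$, and let $\Sigma$ be the set of chosen places. Then $G(\Qp)=\prod_{w\in\Sigma}GL(\VV_w)$. The representation $W=\bigotimes_{w\in\Sigma}S^\lambda(\VV_w^\vee)$, where $S^\lambda$ is the Schur functor, does not depend on $\Sigma$. For $0\le a\le n-1$, let $\pi_{w,a}$ be the discrete series representation of $U(V(w))(F\otimes\mathbb R)$ that has cohomology of bidegree $(a,n-1-a)$ with coefficients in $W^\vee$.

\begin{lemma}\label{pi}
There is a representation $\pi^\infty$ of $G(\ad_f)$ with parameter $\Pi^\sharp$ that has the following properties.
\begin{itemize}
\item[(a)] For every $w$, the representation $\pi_{w,a}\otimes\pi^\infty$ is automorphic if and only if $h_a$ is a weight of $\rho$. It then has multiplicity one.
\item[(b)] The Hecke eigenvalues of $\pi^\infty$ occur in the cohomology of $W^\vee$ only in degree $n-1$, and
\[
\Hom_{G(\ad_f)}\bigl(\pi^\infty,\varinjlim_KH^{n-1}(Z_{\bar E},W^\vee(d))\bigr)\simeq\rho^\vee.
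\]
\end{itemize}
\end{lemma}

\begin{proof}
The component group of $\Pi^\sharp$ has a basis $\epsilon_0,\dots,\epsilon_N$, indexed by $\Pi,\eta_1,\dots,\eta_N$. A member of the adelic packet on $\VV$ defines a character of this group. By incoherence, its value on $\sum\epsilon_i$ is $-1$. By (iii) and Hypothesis \ref{hyp}(c), the group injects into the local component group at $v_0$. We can therefore choose $\pi_{v_0}$ so that the character is $-1$ on $\epsilon_0$ and $+1$ on the other $\epsilon_i$.

Replacing the finite-dimensional archimedean component by $\pi_{w,a}$ changes the character on just one $\epsilon_i$, the one whose summand has the weight $h_a$. So (a) follows from the multiplicity formula \cite[Theorem 1.7.1]{KMSW}. The parameter is generic, so every cohomological representation with these Hecke eigenvalues is in the discrete series at infinity. This proves the first assertion of (b). The second is proved in the Appendix.
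\end{proof}

\section{Iwasawa classes defined by a special cycle}\label{classes}

Fix a decomposition $\VV=\VV'\oplus V''$, where $V''$ is a totally positive hermitian space of dimension $N$ over $E$. It will be chosen in \S\ref{theta}. Put $H=U(\VV')$, and let $\iota:Y\to Z$ be the corresponding map of Shimura varieties. It has dimension $d$ and codimension $N$. At $p$ we write formulas for a single $w\in\Sigma$, the product over $\Sigma$ being understood.

\subsection{Invariant sections}
Write $V=V'\oplus V''=\Qp^N\oplus\Qp^N$ for the decomposition of $\VV_w$. Let $\Gr$ be the Grassmannian of $N$-planes in $V$, with tautological bundle $\CF$, and put
\[
\CW=S^{\lambda^+}(\CF^\vee)\otimes S^{\lambda^-}((V/\CF)^\vee).
\]
Then $W=\Gamma(\Gr,\CW)$. The graphs of the matrices $B:V''\to V'$ form a chart of $\Gr$. On it we identify $\CW$ with its fiber $W_0$ at $B=0$, by translation. The group $H$ acts by $B\mapsto hB$, so it acts simply transitively on the set $\Omega$ where $u=\det B$ is non-zero. The $H$-invariant sections $f\in\Gamma(\Omega,\CW)$ thus form a space of dimension $\dim W_0$.

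These sections are obtained by applying $S^{\lambda^+}$ to $V''^\vee\to\CF^\vee$, and the dual of $S^{\lambda^-}$ to $V''\to V/\CF$. When $\lambda$ is balanced both functors are polynomial, and so $f\in W$.

\subsection{The class}
Let $K(k)$ be the group of $\mat ABCD\in GL(n,\Zp)$ with $A\equiv D\equiv1$ and $C\equiv0$ modulo $p^k$, and take $K_p=K(k)$. This group preserves the ball $\BB=M_N(\Zp)\subset\Gr(\Qp)$. Let $\mathcal C$ be the module of continuous functions from $\BB$ to a stable lattice in $W_0$, and put $W^\circ=W\cap\mathcal C$. The substitutions $B\mapsto b+pB$ define a Hecke operator $U$. Modulo a given power of $p$, enough such substitutions make any element of $\mathcal C$ constant, and constants lie in $W^\circ$. So $W^\circ\to\mathcal C$ induces an isomorphism on cohomology modulo $p^e$, once $U$ is inverted.

Write $x\mapsto[x]$ for the reciprocity map $U(1)(\ad_f)\to\Gamma$. By the reciprocity law for the connected components of $Z$, the pullback to $Z$ of the Galois module $\Lambda$ is the local system attached to $[\det]$. Put $\BB_1=1+p^k\BB$. The function
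\[
\mathbf f(B)=1_{\BB_1}(B)\,[\det B]\,f(B)
\]
is invariant under $K\cap H$. After scaling $f$, it defines a class $\iota_*\mathbf f$ in $H^n(Z,\mathcal C\hat\otimes\Lambda(N))$. We spread everything out over a ring of $S$-integers of $E$, so that cohomology with finite coefficients is finite. Inverting $U$ modulo each open ideal of $\Lambda$ and passing to the limit, we obtain an ordinary class in $H^n(Z,W^\circ\otimes\Lambda(N))$.

Project this class to the Hecke eigensystem dual to that of $\pi^\infty$. By Lemma \ref{pi} and the Hochschild--Serre spectral sequence, the result lies in $H^1(E,H^{n-1}(Z_{\bar E},W(N))\otimes\Lambda)$. A vector $\varphi\in(\pi^\infty)^K$ defines, by Poincar\'e duality, a map $H^{n-1}(Z_{\bar E},W(N))\to\rho$. We let
\[
\kappa(\varphi,f)\in H^1(E,\brho)
\]
be the image of our class.

\begin{lemma}\label{local}
The localization of $\kappa(\varphi,f)$ at each $w$ lies in $\Fil_w^{s_w}$.
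\end{lemma}

\begin{proof}
For $\chi$ of finite order, the specialization of $\mathbf f$ lies in $W\otimes\CS$, where $\CS$ is a finite-dimensional space of locally constant functions on $\BB$. Hence $\kappa(\varphi,f)_\chi$ is the image of the class of a cycle with de Rham coefficients. The corresponding extension is obtained from the cohomology of $Z\setminus\iota(Y)$, so it is de Rham \cite[Theorem 1.1]{DLLZ}. For almost all $\chi$, the constituents of $(\rho/\Fil_w^{s_w})\otimes\chi$ are non-crystalline characters of weight $\le0$, and their $H^1_g$ vanishes. So the image of the class in the cohomology of $\brho/\Fil_w^{s_w}$ vanishes at a dense set of characters, and is zero over $\CQ$.
\end{proof}

\subsection{The vector at $p$}
Let $\tau_1$ and $\tau_2$ be the tempered representations of $GL(N,\Qp)$ that correspond to the part of $\rho^\sharp|_{G_{E_w}}$ with positive weights and to the quotient, respectively. Put $\tau=\tau_1\otimes\tau_2$. Realize $\pi_p$ as the representation induced by $\tau$ from the stabilizer of $B=0$. It contains the compactly supported smooth $\tau$-valued functions of $B$, on which
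\[
\mat A00D\varphi(B)=|\det AD^{-1}|^{-N/2}\tau(A,D)\varphi(A^{-1}BD).
\]
Let $\omega_i$ be the central character of $\tau_i$. If $\varphi$ is supported in $\BB$, then
\begin{equation}\label{eigen}
\sum_{b\in\BB/p\BB}\mat pb01\bigl(1_\BB\cdot\varphi(b+p\,\cdot)\bigr)=p^{N^2/2}\omega_1(p)\,\varphi.
\end{equation}
The eigenvalue has valuation $N^2/2+\sum_{a\ge N}(\frac12-h_a)=|\lambda^-|$, the sum of the entries of $\lambda^-$. On the other hand $\mat p001$ acts on $W_0$ by $p^{-|\lambda^-|}$. So the normalized eigenvalue is a unit.

From now on $\varphi=\varphi^p\otimes1_\BB\, t_1$, where $t_1\in\tau$ has level $p^k$. By linearity we may allow $\varphi^p$ to have coefficients in $\Cp[\Gamma]$. We put
\[
\varphi_\chi(B)=1_{\BB_1}(B)\,\chi_p(\det B)\,t_1\in\pi_p.
\]

\section{A residue in Lie algebra homology}\label{residue}

This section is purely algebraic. We work in $\fg=\mathfrak{gl}(V)$ and assume $\lambda_{N+1}=1$. The invariant sections $f$ now have a pole along $u=0$. Let
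\[
M=\Gamma(\Omega,\CW)[\log u]
\]
be the $\fg$-module of polynomials in the symbol $\log u$. It contains $W$ and all the $f$.

Fix a line $\ell\subset V'$, and let a bar denote the image in $V/\ell$. Put $\fn=\Hom(\bar V,\ell)$ and $\fn_H=\Hom(\bar V',\ell)$. Let $\mathbf e=e_1\wedge\dots\wedge e_d$, where the $e_i$ are a basis of $\fn_H$. Let $\mu\in\mathfrak{gl}(V')$ be a projector onto $\ell$, and put $\fq=\fn\oplus\Qp\mu$. For a $\fg$-module $X$, let $H_q(X)$ be the homology of $\fq$ with coefficients in $X$, the action of $\mu$ on $X$ being replaced by $\mu-d$. It is computed by the cone of $\mu-d$ on the chain complex of $\fn$.

By Kostant's theorem $H_a(\fn,W)$ is irreducible under $GL(\ell)\times GL(\bar V)$, and $\mu$ acts on it by $a-\lambda_{a+1}$. Therefore $H_q(W)$ is
\[
J=H_N(\fn,W)
\]
for $q=N,N+1$, and is zero otherwise. Let $\fc$ be the Casimir element of $\mathfrak{gl}(\bar V')$, shifted so as to kill the character $\det\fn_H$. It acts by a non-zero scalar on every other irreducible algebraic representation.

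\begin{prop}\label{res}
\begin{itemize}
\item[(a)] The operator $\fc$ is locally finite on $H_*(M)$, and $H_*(W)\to H_*(M)$ is an isomorphism on its generalized kernels.
\item[(b)] The class of the cycle $\mu\wedge\mathbf e\otimes f$ in $H_N(M)$ is the image of a unique element $\res f\in J$ killed by $\fc$. The map $f\mapsto\res f$ is injective.
\end{itemize}
\end{prop}

\begin{proof}
Let $\overline{\Gr}$ be the Grassmannian of $N$-planes in $\bar V$. The planes that do not contain $\ell$ form a torsor over $\overline{\Gr}$ under the vector bundle $\bar\fn=\Hom(\bar\CF,\ell)$. The projection maps $\Omega$ onto the set $\bar\Omega$ of graphs of surjections $V''\to\bar V'$, and $q:\Omega\to\bar\Omega$ is affine. A point in a fiber is given by the missing row of $B$. The determinant $u$ is linear in this row, and $\fn_H$ adds to it multiples of the other rows. So, locally on $\bar\Omega$, the fibers have coordinates $y_1,\dots,y_d,u^{\pm1}$, and $\bar\fn$ has the basis $e_i=\partial/\partial y_i$, $e_0=\partial/\partial u$.

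The homology $H_*(\fn,M)$ is the hypercohomology of the chain complex of $\fn$ with coefficients in $q_*\CW[\log u]$. This complex is $\CO_{\bar\Omega}$-linear. The kernel $\fn_0$ of $\CO\otimes\fn\to\bar\fn$ acts on the fibers of $\CW$ as the nilradical attached to the line $\ell\subset V/\CF$. By Kostant's theorem $H_i(\fn_0,\CW)=q^*\CW_i$, where $\CW_i$ is a bundle on $\overline{\Gr}$ on which $\mu$ acts by $i-\lambda_{N+1+i}$. The Poincar\'e lemma holds for $\CO[y,u^{\pm1},\log u]$, so the $\bar\fn$-homology of this ring is $\det\bar\fn$, in degree $N$.

The homology sheaves of our complex are therefore $\det\bar\fn\otimes\CW_i$, in degree $N+i$. On them $\mu$ acts by $N+i-\lambda_{N+1+i}$, which equals $d$ only for $i=0$. Put $\bar\CW=\det\bar\fn\otimes\CW_0$. Then $\mu-d$ is zero on a summand of $H_a(\fn,M)$ isomorphic to $H^{N-a}(\bar\Omega,\bar\CW)$, and is invertible on a complement. In particular $\fc$ is locally finite on $H_*(M)$.

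The map $J\to H^0(\bar\Omega,\bar\CW)$ factors through the irreducible representation $H^0(\overline{\Gr},\bar\CW)$. It is non-zero on Kostant's highest weight cycle. Indeed, at a suitable torus-fixed plane this cycle is a basis of $\det\bar\fn$ tensored with an extremal vector of $\CW_0$. Hence $J=H^0(\overline{\Gr},\bar\CW)$.

Let $\alpha$ be the partition $(1-\lambda_n,\dots,1-\lambda_{N+2})$. Since $\det\bar\CF^\vee=\det\bar V^\vee\otimes\det(\bar V/\bar\CF)$, we have, equivariantly for $GL(\bar V')$,
\[
\bar\CW=\det\fn_H\otimes S^{\lambda^+}(\bar\CF^\vee)\otimes S^\alpha(\bar V/\bar\CF).
\]
Taking the kernel of a surjection makes $\bar\Omega$ a $GL(\bar V')$-torsor over $\PP(V'')$. Under this map $\bar\CF$ descends to the trivial bundle $V''$, and $\bar V/\bar\CF$ descends to the tautological quotient. By the Borel--Weil--Bott theorem, the $\det\fn_H$-isotypic part of $H^*(\bar\Omega,\bar\CW)$ is $S^{\lambda^+}(V''^\vee)\otimes S^\alpha(V'')$, in degree $0$. These sections come from the maps $V''^\vee\to\bar\CF^\vee$ and $V''\to\bar V/\bar\CF$ by applying polynomial functors. They therefore extend to $\overline{\Gr}$. This proves (a).

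The cycle $\mu\wedge\mathbf e\otimes f$ transforms by $\det\fn_H$, so $\res f$ exists by (a). We may compute it locally on $\bar\Omega$, modulo $\fn_0$. The image $\bar f$ of $f$ in $q^*\CW_0$ is killed by $\fn_H$ and by $\mu$. Now $\mu$ acts by $-1$ on $\CW_0$, and $\mu u=-u$. So $\bar f=u^{-1}f_0$ for a section $f_0$ of $\CW_0$ on $\bar\Omega$.

Consider the chain $x=e_0\wedge\mathbf e\otimes f_0\log u$. It satisfies
\[
\partial x=-\mathbf e\otimes\bar f,\qquad(\mu-d)x=-e_0\wedge\mathbf e\otimes f_0.
\]
Cartan's formula $\partial(\mu\wedge x)=-(\mu-d)x-\mu\wedge\partial x$ gives
\[
\partial(\mu\wedge x)=e_0\wedge\mathbf e\otimes f_0+\mu\wedge\mathbf e\otimes\bar f.
\]
Thus $\res f=-e_0\wedge\mathbf e\otimes f_0$.

If this vanishes then $\bar f=0$. By $H$-invariance, $\bar f$ then vanishes for every choice of $\ell$. The value of $f$ at $B=1$ therefore lies in a proper subspace of the fiber that is stable under $GL(\CF)\times GL(V/\CF)$. The fiber is irreducible, so $f=0$.
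\end{proof}

The other factors of $G(\Qp)$, where the weight is balanced, are carried along by tensoring $M$ and $J$ with the corresponding factors of $W$.

\section{The explicit reciprocity law}

Fix a wall $(w,j)$, and let $V=\VV_w$. The results of \S\ref{residue} apply whether or not $w\in\Sigma$, since duality identifies the Grassmannians of $\VV_w$ and $\VV_{\bar w}$. In \S\S\ref{sen}--\ref{restr} we write $W$ and $f$ for their twists $W\otimes\det^j$ and $u^jf$. Let $E'$ be a sufficiently large finite extension of $E_w$, and let $\fg$ now be the Lie algebra of $G(\Qp)$.

\subsection{Review of geometric Sen theory}\label{sen}
Let $\tilde Z$ be obtained from $Z_{E'}$ by adding infinite level at $p$ and all $p$-power roots of unity. Its Galois group over $Z_{E'}$ has Lie algebra $\tilde\fg=\fg\oplus\Qp\Theta$, where $\Theta$ acts by $1$ on $\Qp(1)$. Let $\Ola$ be the sheaf of locally analytic sections of $\widehat\CO$ on $|\tilde Z|$. The Hodge--Tate period map sends $\tilde Z$ to $\PP(V)$, and it sends $\tilde Y$ to $\PP(V')$. We use three results of \cite{RC}.
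\begin{itemize}
\item[(i)] The complex of derived locally analytic vectors of $R\Gamma(\tilde Z_{\text{pro\'et}},\widehat\CO)$ is $R\Gamma(|\tilde Z|,\Ola)$.
\item[(ii)] The subbundle $\fq^0\subset\CO_{\PP(V)}\otimes\tilde\fg$ with fibers $\fn\oplus\Qp(\mu+\Theta)$ annihilates $\Ola$.
\item[(iii)] The bundle on $\PP(V)$ attached to an irreducible representation of the Levi subgroup pulls back to a Tate twist of the corresponding automorphic vector bundle, tensored with $\Ola$.
\end{itemize}
See Theorems 1.1.8--1.1.10 and \S\S4, 6 of \cite{RC}. They are stated there over $\Cp$, and the decompletion in \S7 of that paper gives the present form.

By (ii), $\Ola$ is a module over $\CD=(\CO_{\PP(V)}\otimes U(\tilde\fg))/(\fq^0)$. We omit inverse images from the notation. For a $\fg$-module $X$, let $\Theta$ act by $-d$ and put
\[
\Loc X=\CD\otimes^L_{U(\tilde\fg)}X.
\]
The Koszul resolution of $\CD$ shows that $\Loc X$ is computed by the chain complex of $\fq^0$. On the fiber at $\ell$, that complex has homology $H_*(X)$.

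Let $\CA$ be a Banach representation of $K_p$ that is continuous for the operator norm. It is locally analytic. A class
\[
\xi\in H^i(Z_{E'},\CA^\vee\hat\otimes\Cp(d))
\]
in continuous \'etale cohomology gives a morphism $\CA(-d)\to R\Gamma(\tilde Z_{\text{pro\'et}},\widehat\CO)[i]$. Taking locally analytic vectors is right adjoint to the inclusion of locally analytic representations \cite[Theorem A]{RR}. So by (i) the morphism lifts uniquely to $R\Gamma(|\tilde Z|,\Ola)[i]$. Keeping only the Lie algebra action, we obtain a morphism
\begin{equation}\label{xi}
\xi:\Loc\CA\to\Ola[i]
\end{equation}
in the derived category of $\CD$-modules. The construction is functorial in $\CA$, and by uniqueness it is compatible with restriction to $Y$. For finite-dimensional $\CA$ it becomes a bijection in the limit over $K_p$ and $E'$ along the tower. This follows from the primitive comparison theorem \cite{Sch} and the comparison of group and Lie algebra cohomology \cite{RR}.

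Let $\CJ$ be the bundle on $\PP(V)$ attached to $J$, and let $\CE$ be the automorphic bundle attached to $J^\vee$. The complex $\Loc W$ has homology $\CJ$ in degrees $N$ and $N+1$. Cup product with $\lc$ corresponds to contraction with the linear form dual to $\Theta$, which identifies these two homology sheaves. Hence
\begin{equation}\label{split}
\Loc W\simeq\CJ[N]\oplus\CJ[N+1].
\end{equation}
The two projections are the truncation map and its product with $\lc$.

Apply the same reasoning to the trivial module with $\Theta=0$, whose localization is $\CO\oplus\CO[1]$. The direct image of $\widehat\CO$ on the \'etale site of $Z_{E'}$ vanishes in degrees $\ge2$ \cite[Proposition 6.16]{Sch}. It follows that $\mathcal Ext^a_\CD(\CO,\Ola)=0$ for $a\ge1$. By (iii), $R\Hom_\CD(\CJ,\Ola)$ is then the limit of the $R\Gamma(Z_{E'},\CE)$. The first projection in \eqref{split} thus defines a Hecke-equivariant map
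\[
\HT:H^d(Z_{E'},\CE)\to H^{n-1}(Z_{E'},W^\vee\otimes\Cp(d)).
\]
This is the Hodge--Tate isomorphism onto $(H^{n-1}(Z_{\bar E},W^\vee(d))\otimes\Cp)^{G_{E'}}$. Indeed, it and its analogues in other degrees are surjective onto the invariants, since multiples of $\lc$ vanish geometrically. Comparing dimensions in \eqref{split} and in the Hochschild--Serre sequence shows that they are injective.

For $Y$ we have likewise a sheaf of rings $\CD_H$ and a functor $\Loc_H$. Let $\CK$ be the line bundle on $\PP(V')$ attached to $\det\fn_H$. Then $\Loc_H\Qp\simeq\CK[d]\oplus\CK[N]$, and we obtain
\[
\HT_Y:H^d(Y_{E'},\Omega^d)\to H^{2d}(Y_{E'},\Cp(d)).
\]
The eigenvector $\res f$ defines a map $\CK\to\CJ|_{\PP(V')}$, and dually a map $\iota^*\CE\to\Omega_Y^d$.

\subsection{Restriction to the cycle}\label{restr}

\begin{prop}\label{law}
Let $M\to\CA$ be a map of $\fg$-modules that sends $f$ to a vector fixed by $K\cap H$. Let $\xi\in H^{n-1}(Z_{E'},\CA^\vee\hat\otimes\Cp(d))$. Suppose that, at some smaller level, the pullback of $\xi$ along $W\to\CA$ is $\HT(\omega)$. Then
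\[
\langle\iota^*\xi,f\rangle=\pm\lc\cup\HT_Y\langle\iota^*\omega,\res f\rangle\quad\text{in }H^{2d+1}(Y_{E'},\Cp(d)).
\]
\end{prop}

\begin{proof}
We may shrink $K_p$ and enlarge $E'$. Let $i:\PP(V')\to\PP(V)$ be the inclusion. Since $\fq_H^0\subset i^*\fq^0$, the derived pullback $Li^*$ takes $\CD$-modules to $\CD_H$-modules. From \eqref{xi} we get
\[
\xi_M:Li^*\Loc M\to\Ola_Y[2d+1].
\]
The vector $f$ gives a map $\Loc_H\Qp\to Li^*\Loc M$, whose composite with $\xi_M$ is $\langle\iota^*\xi,f\rangle$. Since $H^{d+1}(Y,\Omega^d)=0$, this class has the form $\lc\cup\HT_Y(\omega')$. Up to sign, $\omega'$ is the composite of $\xi_M$ with
\[
a:\CK[N]\to\Loc_H\Qp\to Li^*\Loc M.
\]

The complex $Li^*\Loc M$ is computed by a complex of $SL(V')$-equivariant quasi-coherent sheaves on the homogeneous space $\PP(V')$. Its homology sheaves are therefore determined by their fibers, which are the $H_q(M)$. The element $\fc$ defines a central section of $\CD_H$. It is zero on $\CK$, and by Proposition \ref{res}(a) it is invertible on the cone of $Li^*\Loc W\to Li^*\Loc M$. So there are no non-zero morphisms from $\CK[N]$ to this cone, and $a$ factors through a map
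\[
b:\CK[N]\to Li^*\Loc W.
\]
On homology, $a$ sends $\mathbf e$ to the class of $\mu\wedge\mathbf e\otimes f$. The composite of $b$ with the truncation $Li^*\Loc W\to i^*\CJ[N]$ is therefore $\res f$. By hypothesis, the restriction of $\xi_M$ to $Li^*\Loc W$ is this truncation followed by $\iota^*\omega$. Hence $\xi_M\circ a=\langle\iota^*\omega,\res f\rangle$.
\end{proof}

\subsection{Pairings and periods}
The weight $h_N$ at $w$ belongs to $\rho$. So $\pi=\pi_\infty\otimes\pi^\infty$, with $\pi_\infty=\pi_{w,N}$, is an automorphic representation of $U(V(w))$. We write $G$ and $H$ also for the unitary groups of the nearby spaces, and put
\[
P_\chi(\varphi)=\int_{H(F)\backslash H(\ad)}\varphi(h)\chi(\det h)\,dh\qquad(\varphi\in\pi).
\]
Let $K_\infty$ be the maximal compact subgroup attached to a point of the symmetric space of $H$.

\begin{thm}\label{period}
There is an injective linear map $f\mapsto v(f)$ from the invariant sections to the $K_\infty\cap H$-fixed vectors in the minimal $K_\infty$-type of $\pi_\infty\otimes\chi_\infty$, such that on $j$
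\[
\Col_{w,s_w}(\kappa(\varphi,f))(\chi)\doteq\gamma(\delta_{w,s_w}\chi)\,P_\chi\bigl(v(f)\otimes\varphi^p(\chi)\otimes\varphi_\chi\bigr).
\]
\end{thm}

\begin{proof}
Choose $m\ge k$ at least as large as the conductor exponent of $\chi$. Let $\CS$ be the space of functions on $\BB/p^m\BB$. Let $\CA$ be the space of sections of $\CW$ on $\BB$ that are analytic on each coset of $p^m\BB$. We twist $\CA$ and its subspace $W\otimes\CS$ by $\chi\circ[\det]$.

Put $\nu=\chi_p(u)1_{\BB_1}\in\CS$. The series $\log u$ converges on $\BB_1$, so multiplication by $\nu$ defines a map of $\fg$-modules $M\to\CA$. It sends $u^jf$ to the specialization of $\mathbf f$.

The representation $\pi\otimes\chi$ contributes to $H^d(Z,\CE)$. Apply $\HT$ to the classes attached to the vectors $\varphi^p(\chi)\otimes\nu't_1$, for $\nu'\in\CS$. This gives a class with coefficients in $(W\otimes\CS)^\vee\otimes\Cp(d)$. By \eqref{eigen}, it is an eigenclass for the transpose $U'$ of $U$, with a unit eigenvalue $\alpha$. On the unit ball of the kernel of $\CA^\vee\to(W\otimes\CS)^\vee$, the operator $U'^{\,m+1}$ is divisible by $p$. So $U'-\alpha$ is invertible on the cohomology of that kernel, and our class lifts to an eigenclass $\xi$ with coefficients in $\CA^\vee$.

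Modulo each power of $p$, the difference between $\iota_*\mathbf f$ and the ordinary class of \S\ref{classes} is killed by a power of $U$. The two classes therefore have the same cup product with $\xi$. By the projection formula,
\[
\langle\kappa(\varphi,f)_\chi,x_\chi\rangle=\pm\tr_Y\langle\iota^*\xi,u^jf\rangle\quad\text{in }H^1(E',\Cp).
\]
Here $x_\chi$ is the non-zero Galois invariant in $(\rho\otimes\chi)^\vee\otimes\Cp$ defined by $\HT$.

Changing $\chi$ by a character of finite order multiplies the coherent classes by a locally constant function on $Z$. So $x_\chi$ is independent of $\chi$, up to a monomial. The weight $0$ of $\rho\otimes\chi$ belongs to $\delta_{w,s_w}\chi$. Hence the left side is $\lc$ times the dual exponential in \eqref{col}, up to a monomial.

By Proposition \ref{law}, the right side is $\pm\lc$ times the trace of $\HT_Y\langle\iota^*\omega,\res(u^jf)\rangle$. Here $\omega$ is the class attached to $\varphi^p(\chi)\otimes\varphi_\chi$. The functional $\tr_Y\circ\HT_Y$ is a non-zero multiple of integration, because both are invariant under $H(\ad_f)$, which permutes the components of $Y$ transitively.

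Let $\fp^-$ and $\fp^-_H$ be the antiholomorphic tangent spaces. The class $\omega$ is represented by a $K_\infty$-map $\Lambda^d\fp^-\otimes J\to\pi_\infty\otimes\chi_\infty$. By \cite{VZ} this is the projection onto the minimal $K_\infty$-type, whose highest weight is the sum of those of $\Lambda^d\fp^-$ and $J$. Let $v(f)$ be the image of the product of a basis of $\Lambda^d\fp_H^-$ with $\res(u^jf)$. The integral over $Y$ is then the stated period.

In the Borel--Weil model the projection is multiplication of sections on a flag variety. It therefore kills no non-zero pure tensor, and $v$ is injective by Proposition \ref{res}(b).
\end{proof}

\section{Theta lifts and the Rallis inner product formula}\label{theta}

\subsection{The global lift}
We use the theta correspondence from $G$ to $G'=U(N,N)$, with trivial splitting characters, normalized so as to preserve parameters. Let $\sigma^\infty$ be the lift of $\pi^\infty$. Let $\sigma_\infty$ be the holomorphic discrete series with the infinitesimal character of $\pi_\infty$. Its minimal type has dimension $\dim W_0$. The representation $\sigma=\sigma_\infty\otimes\sigma^\infty$ \emph{does not depend on the wall}.

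On every wall, the local lifts of $\pi\otimes\chi$ are the components of $\sigma\otimes\chi$. At finite places this is clear. At infinity it follows from the description of the correspondence on discrete series \cite{Li,Pa}. Indeed, at a definite place the Harish-Chandra parameter has $N$ positive and $N$ negative entries. At $w$, the part belonging to $U(n-1)$ has $N$ positive and $N-1$ negative entries, and the part belonging to $U(1)$ is $\frac12$.

We fix local lifting maps $\theta_v$. At non-split places they do not depend on $\chi$ within its type. Let $S$ be a sufficiently large finite set of places, containing those above $p$ and $\infty$. Outside $S$ we normalize $\theta_v$ on spherical vectors. At a split place in $S$, the Weil representation has a model on functions $\Phi$ on $M_n(F_v)$, and we take the convergent integral
\[
\theta_v(\Phi,\varphi)=\int_{GL(n,F_v)}\Phi(x)\,|\det x|^{N}\,(\pi_v\otimes\chi_v)(x^{-1})\varphi\,d^\times x.
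\]

The global lift of $\pi\otimes\chi$ is cuspidal, since temperedness at an unramified split place excludes a lift to $U(N-1,N-1)$. By Howe duality and multiplicity one for $G'$ \cite{Mok}, there is a scalar $c(\chi)$ such that
\begin{equation}\label{c}
\theta(\Phi,\varphi\chi)=c(\chi)\,\bigl(\otimes_v\theta_v(\Phi_v,\varphi_v)\bigr)\,\chi.
\end{equation}
If $\sigma$ is not cuspidal automorphic we put $c(\chi)=0$.

\begin{lemma}\label{rallis}
On every wall,
\[
c(\chi)^2\doteq L^S(\tfrac12,\Pi^\sharp\otimes\chi)\prod_{v\in S\ \mathrm{split}}\gamma(\tfrac12,\pi_v\otimes\chi_v)^{-1}.
\]
\end{lemma}

\begin{proof}
Conjugate-linear involutions of $V(w)$ and of the skew-hermitian space define involutions $\dagger$ of $G$ and $G'$ over $F$. They take $\pi\otimes\chi$, $\sigma\otimes\chi$ and the Weil representation to their contragredients, and they commute with theta lifting. Pair a theta lift with the $\dagger$-transform of another. By \eqref{c}, the result is $c(\chi)^2$ times a non-degenerate pairing on $\sigma$ that is independent of $\chi$.

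By the Rallis formula \cite{I,GQT}, the result is also a non-zero constant times $L^S(\frac12,\Pi^\sharp\otimes\chi)\prod_{v\in S}Z_v$, where
\[
Z_v=\int_{G(F_v)}\langle x\Phi,\Phi'^\dagger\rangle\,\langle x\varphi,\varphi'^\dagger\rangle\,\chi_v(\det x)\,dx.
\]
For tempered representations $Z_v$ converges, and it is a non-zero multiple of the pairing of the two local lifts \cite{GI,Li,GQT}. At non-split places the multiple is independent of $\chi$.

At a split place, a change of variables shows that $Z_v$ is the pairing of $\theta_v(\Phi,\varphi)$ with the analogous integral for $\Phi'^\dagger$ and $\varphi'^\dagger$. Up to fixed translations, $\dagger$ is the inverse transpose on the group and the Fourier transform on $\Phi'$. Now $\theta_v$ is the Godement--Jacquet integral for $(\pi_v\otimes\chi_v)^\vee$ at $s=\frac12$. Its functional equation \cite{GJ} gives the factor $\gamma(\frac12,\pi_v\otimes\chi_v)^{-1}$, up to a monomial.
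\end{proof}

\subsection{Fourier coefficients}
Suppose $\sigma$ is cuspidal automorphic. Fix a non-zero $t_0\in\tau$ of level $p^{k_0}$, and put $\varphi_0=1_\BB\, t_0\in\sigma_p=\pi_p$. By weak approximation there is a pure tensor $\phi\in\sigma^\infty$, with component $\varphi_0$ at $p$, whose associated holomorphic form is non-zero on the identity component. Let $T>0$ be the index of a non-zero Fourier coefficient $a_T$ of this form. Then $T$ is integral at $p$.

We take $V''$ to be the space with Gram matrix $T$, and we let $x_0\in\VV^N$ be its basis. We enlarge $S$ so that all the data are unramified outside it. In the Schr\"odinger model, Witt's theorem gives the usual unfolding
\begin{equation}\label{unfold}
a_T(\theta(\Phi,\varphi\chi))=P_\chi(\otimes_v\av_v),\qquad
\av_v=\int_{H(F_v)\backslash G(F_v)}\Phi_v(x^{-1}x_0)\,(\pi_v\otimes\chi_v)(x)\varphi_v\,dx.
\end{equation}
Here $\av_v$ is taken in the $H(F_v)$-coinvariants of $\pi_v\otimes\chi_v$.

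At finite places away from $p$, we choose $\Phi_v$ and $\varphi_v$, independent of $\chi$ and of the wall, with $\theta_v(\Phi_v,\varphi_v)=\phi_v$. Finite sums are allowed. At a split place in $S$, it suffices to take for $\Phi_v$ a multiple of the characteristic function of a small open subgroup of $GL(n,F_v)$, since $\chi_v$ is unramified. The product of these $\av_v$ is a finite sum of translates, weighted by values of $\chi$. It is therefore represented by $\varphi^p(\chi)$, for a vector $\varphi^p$ with coefficients in $\Cp[\Gamma]$.

\subsection{Local factors at $p$}
Put $t_1=\tau(-1,T^{-1})t_0$, and choose $k$ so that $t_1$ has level $p^k$.

\begin{lemma}\label{atp}
For $\chi$ of large conductor, there is a $\Phi_p$ such that
\[
\theta_p(\Phi_p,\varphi_0)=\varphi_0,\qquad\av_p\doteq\gamma(\tfrac12,\tau_2\otimes\chi_p)^{-1}\varphi_\chi.
\]
\end{lemma}

\begin{proof}
Write $\chi$ for $\chi_p$, and let $p^m$ be its conductor. Let $K'\subset K(k_0)$ be the subgroup where $C\equiv0\pmod{p^m}$, and put $\Phi=(\chi\circ\det)1_{K'}$. Then $\theta_p(\Phi,\varphi_0)$ is a constant times $p^{-mN^2}\varphi_0$.

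The Schr\"odinger model is obtained by Fourier transform in the last $N$ columns. It consists of functions of $a=\binom AC$ and $b=(b_1,b_2)$. The Gram matrix is $ba$, and $x_0=\bigl(\binom01,(0,T)\bigr)$. The transform of $\Phi$ is supported where $A\equiv1\pmod{p^{k_0}}$, $C\equiv0\pmod{p^m}$ and $b_1$ is integral. There it equals $\chi(\det A)\mathcal G(b_2)$, with
\[
\mathcal G(b_2)=\int_{1+p^{k_0}\BB}\chi(\det D)\,\psi(\tr b_2D)\,dD.
\]
Choose a scalar $\beta\in p^{-m}\Zp^\times$ with $\chi(1+y)=\psi(-\beta y)$ for $y\in p^{m-k_0}\Zp$. Then $\mathcal G$ is supported on $\beta(1+p^{k_0}\BB)$, where it transforms by $\chi^{-1}\circ\det$. Apply the Godement--Jacquet functional equation for $\tau_2\otimes\chi$ to $\mathcal G$. Both integrands are constant on their supports, and we get
\begin{equation}\label{gauss}
\mathcal G(\beta)\,\chi(\beta)^N\,\omega_2(\beta)\,p^{mN^2/2}\doteq\gamma(\tfrac12,\tau_2\otimes\chi)^{-1}.
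\end{equation}

The support meets $\{ba=T\}$ in a single $K'$-orbit, that of $x_1=\bigl(\binom10,(T,\beta)\bigr)$. Its volume, computed in the coordinates $A,C,b_2$, is independent of $m$. The integrand of $\av_p$ is constant on it. The element
\[
y=\mat0{\beta T^{-1}}1{\beta T^{-1}}
\]
takes $x_1$ to $x_0$. So $\av_p\doteq\mathcal G(\beta)\chi(\beta)^N\pi_p(y)\varphi_0$.

On the chart, $y$ acts by $B\mapsto(1+\beta^{-1}BT)^{-1}$. For $B\in\BB$, the Levi component of its automorphy factor is $(-1,\beta T^{-1})$, up to elements that fix $t_0$. Hence
\[
\pi_p(y)\varphi_0=p^{mN^2/2}\,\omega_2(\beta)\,1_{1+p^m\BB T}\;t_1.
\]
Averaging over $K\cap H$ replaces $1_{1+p^m\BB T}\,t_1$ by a constant times $p^{-mN^2}\varphi_\chi$. The lemma now follows from \eqref{gauss} on rescaling $\Phi$.
\end{proof}

\subsection{Local factors at $\infty$}

\begin{lemma}\label{atinf}
Fix a wall. For $f$ outside a proper subspace, there are $\Phi_\infty$ and $\varphi_\infty$ with $\av_\infty=v(f)$ and $a_T(\theta_\infty(\Phi_\infty,\varphi_\infty)\otimes\phi)\ne0$.
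\end{lemma}

\begin{proof}
On $\pi_\infty\otimes\chi_\infty$ consider the convergent integral
\[
I(v,v')=\int_{H(F\otimes\mathbb R)}\langle hv,v'\rangle\,dh.
\]
A diagonal matrix coefficient of a non-zero vector in the minimal type of a discrete series is positive on $\exp\fp$, where $\fp$ is the non-compact part of the Lie algebra \cite{Sun}. By the Cartan decomposition of $H$, the form $I$ is therefore positive definite on the span $R$ of the $v(f)$. By Theorem \ref{period}, $\dim R=\dim W_0$.

Each $v'\in R$ is fixed by convolution with some compactly supported smooth function. So $v'=\av_\infty(\Phi',v')$, with $\Phi'$ compactly supported on the $N$-tuples with invertible Gram matrix. Let $N'$ be the Siegel unipotent subgroup of $G'$. Restrict to $N'$ the matrix coefficient of $\theta_\infty(\Phi,\varphi)$ and $\theta_\infty(\Phi',v')$, and write it as a Rallis integral. It is then the Fourier transform of a continuous function of the Gram matrix, whose value at $T$ is a non-zero constant times $I(\av_\infty(\Phi,\varphi),v')$. This number therefore depends only on $\theta_\infty(\Phi,\varphi)$.

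We thus obtain a conjugate-linear injection of $R$ into the space of functionals on $\sigma_\infty$ that transform under $N'$ by the character attached to $T$. A holomorphic discrete series is generated by its minimal type under the Lie algebra of $N'$. So this space has dimension at most $\dim W_0$, and the injection is a bijection. The non-zero functional $a_T(\,\cdot\otimes\phi)$ corresponds to some $v'\ne0$. It remains to choose $f$ with $I(v(f),v')\ne0$.
\end{proof}

There are finitely many walls, so we can choose one $f$ that is good for all of them.

\begin{prop}\label{square}
There are a class $\kappa\in H^1(E,\brho)$ and an element $A_s\in\CQ^\times$ with the following properties. The localization of $\kappa$ at each $w$ lies in $\Fil_w^{s_w}$. On every wall $(w,j)$,
\[
\Col_{w,s_w}(\kappa)(\chi)^2\doteq A_s(\chi)\,L^*(\Pi,\chi).
\]
\end{prop}

\begin{proof}
The CM type of $\eta_i\chi$ is the same on all walls. So a single Katz measure $L_{\eta_i}$ satisfies $L_{\eta_i}(\chi)\doteq L^*(\eta_i,\chi)$ on all of them \cite{Kz,HT}. Since $\eta_i$ has root number $+1$, this measure has finite $\mu$-invariant \cite[Theorem A]{Hs}, and so it is non-zero. Let $A_s$ be the product of the $L_{\eta_i}$, of the inverse Euler factors of $\Pi^\sharp\otimes\chi$ at the finite $v\in S$ prime to $p$, and of the factors $\gamma(\frac12,\pi_v\otimes\chi_v)^{-1}$ at those $v$ that split. This is a non-zero element of $\CQ$, independent of the wall.

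If $\sigma$ is not cuspidal automorphic, Lemma \ref{rallis} shows that $\kappa=0$ has the required properties. Otherwise take $\kappa=\kappa(\varphi^p\otimes1_\BB\,t_1,f)$. The local conditions hold by Lemma \ref{local}. Let $P(\chi)$ be the period in Theorem \ref{period}. By \eqref{c}, \eqref{unfold} and Lemmas \ref{atp} and \ref{atinf},
\[
P(\chi)\doteq c(\chi)\prod_\Sigma\gamma(\tfrac12,\tau_2\otimes\chi).
\]
By Lemma \ref{rallis}, the factor at $w'\in\Sigma$ in $P(\chi)^2$ is $\gamma(\frac12,\tau_2\otimes\chi)/\gamma(\frac12,\tau_1\otimes\chi)$. Let $\rho^{\sharp,+}$ denote the part of $\rho^\sharp$ with positive weights. By duality, this factor is the product of the $\gamma(\rho^{\sharp,+}\otimes\chi)^{-1}$ at $w'$ and $\bar w'$. Separating $\Pi$ from the $\eta_i$ gives
\[
P(\chi)^2\doteq A_s(\chi)\prod_{w'}\gamma(\Fil_{w'}^{s_{w'}}\otimes\chi)^{-1}L^{(p)}(\tfrac12,\Pi\otimes\chi).
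\]
Passing from $s$ to $s-w$ removes $\delta=\delta_{w,s_w}\chi$ from the filtration at $w$, and adds $\delta^\vee(1)$ at $\bar w$. This multiplies the product by $\pm\gamma(\delta)^2$, which is the factor supplied by Theorem \ref{period}.
\end{proof}

\section{Global duality and the main theorem}\label{mainsec}

We now let the odd signature vary.

\begin{thm}\label{main}
Let $E$ be a CM field of degree $2g\ge4$, let $p$ be an odd prime that splits completely in $E$, and let $\Pi$ satisfy Hypothesis \ref{hyp}.
\begin{itemize}
\item[(a)] The function $L_r$ of Definition \ref{branch} exists for every even signature $r$.
\item[(b)] For every odd signature $s$ there is a class $\kappa_s\in H^1(E,\brho)\otimes\bar\CQ$ whose localization at each $w$ lies in $\Fil_w^{s_w}$, and such that
\[
\Col_{w,s_w}(\kappa_s)\doteq\CL_{s-w}\qquad\text{whenever }s_w>0.
\]
\item[(c)] Let $s$ and $t$ be odd signatures with $|s_w-t_w|\le1$ for all $w$. There are monomials $c_w$ such that
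\[
\sum_{w\,:\,s_w=t_w+1}c_w\,\CL_{s-w}\,\CL_{t-\bar w}=0.
\]
\end{itemize}
\end{thm}

\begin{proof}
Let $r$ be even. For each $w$ with $r_w<N$ we can write $r=s-w$. Proposition \ref{square} then gives an element
\[
L^{(w)}=A_s^{-1}\Col_{w,s_w}(\kappa)^2\in\CQ.
\]
It interpolates $L^*(\Pi,\chi)$ on all the corners of $r$ that have the weight $0$ at $w$. If $w$ and $w'$ lie over different places of $F$, there is a corner with the weight $0$ at both, so $L^{(w)}\doteq L^{(w')}$. Since $g\ge2$, we can compare $L^{(w)}$ and $L^{(\bar w)}$ through a third place. All the $L^{(w)}$ therefore agree up to monomials, which proves (a).

For (b), put $\kappa_s=A_s^{-1/2}\kappa$. The square roots of a monomial are monomials, because $p$ is odd.

For (c), apply \eqref{recip} to $\kappa_s$ and $\kappa_t$. The term at $w$ pairs $\Fil^{s_w}_w$ with $\Fil_{\bar w}^{N-t_w}$, so it vanishes if $s_w\le t_w$. If $s_w=t_w+1$, then by \eqref{dual} it is a monomial times $\Col_{w,s_w}(\kappa_s)\Col_{\bar w,t_{\bar w}}(\kappa_t)$.
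\end{proof}

Equation \eqref{wick} is the case in which $s$ is reached by crossing the first wall and $t$ by crossing the other three.

For a signature $r$, the space $\bigoplus_wH^1(E_w,\brho)/\Fil_w^{r_w}$ has dimension $gN$, and the Coleman maps trivialize its determinant. The projection of $\CH$ to this space thus defines a linear form
\[
D_r:\det\CH\to\CQ.
\]
It is non-zero when the Selmer group with local conditions $\Fil_w^{r_w}$ is torsion.

\begin{thm}\label{zeta}
Under the same hypotheses, let $s$ be odd, and let $r=s-w$ and $r'=s-w'$. Then
\[
L_r\,D_{r'}\doteq L_{r'}\,D_r.
\]
If $D_r\ne0$ for all even $r$, there is a single element $z\in\bigwedge^{gN}H^1(E,\brho)$ such that $D_r(z)\doteq L_r$ for every even signature $r$.
\end{thm}

\begin{proof}
We may assume $w\ne w'$, and we extend scalars to $\bar\CQ$. If the image of $\kappa_s$ in $\CH$ is zero, then $L_r=L_{r'}=0$. Suppose it is not. Let $\CH_0\subset\CH$ be the subspace defined by the local conditions $\max(r,r')$. These are the conditions $s$, relaxed by one step at $\bar w$ and at $\bar w'$. Thus $\dim\CH_0\ge2$. If the dimension is larger than $2$, then $D_r=D_{r'}=0$.

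Otherwise complete $\kappa_s$ to a basis $\kappa_s,y$ of $\CH_0$. Put $b=\Col_{\bar w,s_{\bar w}+1}(y)$, and define $b'$ likewise for $w'$. Up to signs and a common factor, $D_r$ and $D_{r'}$ are determinants of triangular $2\times2$ matrices on $\CH_0$. They equal $\CL_rb'$ and $\CL_{r'}b$ respectively, up to monomials. By \eqref{recip} for $\kappa_s$ and $y$, we have $\CL_rb\doteq\CL_{r'}b'$. Therefore
\[
L_r\cdot\CL_{r'}b=\CL_r\CL_{r'}\cdot\CL_rb\doteq L_{r'}\cdot\CL_rb',
\]
which is the first assertion.

Any two even signatures are joined by a chain of such pairs. So if no $D_r$ vanishes, the element $L_r/D_r$ of $\det\CH$ is independent of $r$, up to a monomial. We take for $z$ any lift of it.
\end{proof}

\section{Open questions}

\subsection{Rankin--Selberg products}
For $U(m+1)\times U(m)$ one would like to avoid assuming that the tensor product is automorphic. One can add Hecke characters to both factors until the weights interlace, and use the diagonal cycle. The auxiliary factors then include standard $L$-functions of the two representations. Their non-vanishing would have to replace the theorem of \cite{Hs} in Proposition \ref{square}.

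\subsection{The coefficients}
The constants in the monomials $c_w$ involve complex and $p$-adic periods in several signatures. With motivic normalizations of the branches one expects them to be algebraic. This should be closely tied to the factorization of automorphic periods.

\subsection{Non-vanishing}
The branches are non-zero for $N=1$ by \cite{Hs}, and they are expected to be non-zero always. Is $D_r\ne0$ whenever $L_r\ne0$? Tame norm relations for the classes $\kappa_s$ should be the way to prove this.

\subsection{More variables}
In a Hida family of Rankin--Selberg products, a chamber can have many independent walls above a single prime. Relations like \eqref{wick} should therefore appear already over an imaginary quadratic field. A proof would require Proposition \ref{law} for non-compact Shimura varieties, and control of the periods as the weight varies. The cyclotomic variable seems to be beyond the reach of special cycles.

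\appendix
\section{The Galois action on cohomology}

We finish the proof of Lemma \ref{pi}(b). It is a case of Kottwitz's description of the cohomology, which is often admitted as a hypothesis, as in \cite{LL,Di}. Hypothesis \ref{hyp}(b) is used only here, and it can be dropped by a reader who grants that description.

Let $\rho_0$ be the semisimplified dual of the multiplicity space in Lemma \ref{pi}(b). By part (a) of that lemma and the comparison theorem \cite{DLLZ}, it has dimension $N$ and the same Hodge--Tate weights as $\rho$. We use the congruence relation in the following weak form: at almost all places of $E$ split over $F$, every eigenvalue of Frobenius on $\rho_0$ is an eigenvalue on $\rho^\sharp$. See \cite{We} for the PEL case and \cite{DHKZ} for Shimura varieties of abelian type.

Let $\mathbb G$ be the Zariski closure of the image of $G_E$ in $GL(\rho_0\oplus\rho^\sharp)$. By Chebotarev's theorem, the same inclusion of eigenvalues holds for all elements of $\mathbb G$. Let $\mathbb T$ be a maximal torus containing a Hodge--Tate cocharacter. Every weight of $\mathbb T$ on $\rho_0$ is a weight on $\rho^\sharp$. The Hodge--Tate weights of $\rho^\sharp$ are distinct, so $\rho_0$ and $\rho$ have the same $\mathbb T$-weights. They are therefore isomorphic on the identity component, where they are irreducible by Hypothesis \ref{hyp}(b). It follows that $\rho_0=\rho\otimes\nu$ for a character $\nu$ of $\pi_0(\mathbb G)$.

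By the same hypothesis, every component of $\mathbb G$ contains an element $x$ that acts on $\rho$ by a scalar. Let $\beta$ be a weight of $\mathbb T$ on $\rho$. For all $t\in\mathbb T$, the number $\nu(x)\rho(x)\beta(t)$ is an eigenvalue of $xt$ on $\rho^\sharp$. Since $\mathbb T$ is irreducible, this function of $t$ is identically equal to one of the functions $\rho(x)\beta'(t)$ or $\eta_i(x)\eta_i(t)$. The weights of $\rho^\sharp$ are distinct, so it must be $\rho(x)\beta(t)$. Thus $\nu=1$ and $\rho_0\simeq\rho$. Since $\rho$ is irreducible, no semisimplification was needed. \qed

\end{document}
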